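\documentclass[12pt, a4paper]{article}
\usepackage{amssymb, amsmath, amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}
\newcommand{\oF}{\mathfrak o}
\newcommand{\pF}{\mathfrak p}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\KK}{\mathfrak K}
\newcommand{\XX}{\mathfrak X}
\newcommand{\TT}{\mathcal T}
\newcommand{\JJ}{\mathcal J}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}
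\newcommand{\BB}{\mathcal B}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}

\title{Admissible unitary completions for $\GL_2(F)$\\ with prescribed socle modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $F\neq\Qp$ be a finite extension of $\Qp$, with $p$ arbitrary. Let $V$ be an absolutely irreducible, infinite dimensional, locally $\Qp$-rational representation of $\GL_2(F)$ with unitary central character and positive slopes. We prove that every non-zero semisimple admissible mod $p$ representation with the right central character is the socle of the reduction of an admissible unitary completion of $V$. The conditions on the central character and on the slopes are necessary, and the statement fails for $\Qp$.
\end{abstract}

\tableofcontents

\section{Introduction}
Fix a prime $p$ and a finite extension $F$ of $\Qp$. Write $\oF$ for its ring of integers, $\varpi$ for a uniformizer and $q$ for the size of the residue field, and put $G:=\GL_2(F)$, $K:=\GL_2(\oF)$. The coefficient field $L$ is a finite extension of $\Qp$ which receives $[F:\Qp]$ embeddings of $F$. Its ring of integers is $A$ and its residue field is $k$. We study the representations
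\begin{equation}\label{V}
V=\pi\otimes_L W,\qquad W=(\eta\circ\det)\otimes\bigotimes_{\epsilon:F\hookrightarrow L}(\Sym^{m_\epsilon}L^2)^{\epsilon},
\end{equation}
where $\pi$ is an absolutely irreducible, infinite dimensional, smooth $L$-representation of $G$ and $\eta:F^\times\to L^\times$ is a continuous character. The central character of $V$ is denoted by $\zeta$. A \textit{unitary completion} of $V$ is its completion $E$ for a $G$-invariant norm with values in $|L|$. The \textit{reduction} of $E$ is $\ov E:=E^0\otimes_A k$, where $E^0$ is the unit ball.

Pa\v{s}k\={u}nas proved the following for $p>2$, \cite[Thm.~1.1]{pas}. Fix $W$, a Bernstein component, and a representation $\tau$ of $K$ typical for it. Let $\kappa$ be an absolutely irreducible admissible $k$-representation of $G$ on which $\varpi$ acts trivially, and suppose that $\soc_K\kappa$ shares a constituent with the reduction of $\tau\otimes W$. Then, after a finite extension of $L$, there is \textit{some} irreducible $\pi$ in the component such that $\pi\otimes W$ has an admissible unitary completion whose reduction contains $\kappa$. The construction does not tell which $\pi$ occurs. We show that for $F\neq\Qp$ one may prescribe $\pi$ and $\kappa$ independently of each other.

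Let $N_0:=\bigl(\begin{smallmatrix}1&\oF\\0&1\end{smallmatrix}\bigr)$. The operator $U:=\sum_{z\in\oF/\varpi}\bigl(\begin{smallmatrix}\varpi&z\\0&1\end{smallmatrix}\bigr)$ acts locally finitely on $V^{N_0}$. The valuations of its non-zero eigenvalues are the \textit{slopes} of $V$.

\begin{thm}\label{A}
Assume $F\neq\Qp$. Let $V$ be as in \eqref{V}, with $\zeta$ unitary and all slopes positive. Let $\kappa\neq0$ be an admissible smooth $k$-representation of $G$ with central character $\bar\zeta$, which is generated by its $K$-socle; for example, $\kappa$ may be irreducible or semisimple. Then there is an admissible unitary $L$-Banach space representation $E$ of $G$ such that
\begin{itemize}
\item[(i)] $E$ is a unitary completion of $V$;
\item[(ii)] $\ov E$ contains $\kappa$, and every non-zero $G$-stable subspace of $\ov E$ meets $\kappa$.
\end{itemize}
In particular $\soc_G\ov E\cong\soc_G\kappa$.
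\end{thm}

When $\zeta$ is unitary, the condition on the slopes reads as follows. It is empty if $\pi$ is supercuspidal. It means $\dim W>1$ if $\pi$ is special. If $\pi=\Ind_B^G\chi_1\otimes\chi_2|\cdot|^{-1}$ (unnormalized induction from the upper triangular matrices, $|\varpi|=q^{-1}$), it means $\val(\chi_i\eta(\varpi))<0$ for $i=1,2$. This is the strict form of Emerton's necessary condition for the existence of an invariant norm, \cite{em}. It cannot be weakened:

\begin{cor}\label{B}
Assume $F\neq\Qp$ and let $V$ be as in \eqref{V}. The following are equivalent:
\begin{itemize}
\item[(a)] $\zeta$ is unitary and all slopes of $V$ are positive;
\item[(b)] $\zeta$ is unitary, and as $E$ runs over the admissible unitary completions of $V$, $\soc_G\ov E$ runs over all non-zero semisimple admissible $k$-representations of $G$ with central character $\bar\zeta$;
\item[(c)] $V$ has an admissible unitary completion whose reduction has length greater than $2$, possibly infinite.
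\end{itemize}
\end{cor}

For $F\neq\Qp$, Theorem \ref{A} contains \cite[Thm.~1.1]{pas}. Indeed, the hypothesis on $\soc_K\kappa$ there forces the central characters to agree on $\oF^\times$, and over a finite extension of $L$ every Bernstein component contains a $\pi$ for which $\zeta(\varpi)=1$ and the slopes are positive. Theorem \ref{A} adds that $\pi$ is given in advance, that no condition on weights is needed, that $\kappa$ may be reducible, that $L$ need not be enlarged, and that $p=2$ is allowed.

The theorem is false for $F=\Qp$. In that case a principal series $V$ with $\chi_1\neq\chi_2$ and positive slopes has a single unitary completion up to equivalence of norms, by Berger--Breuil \cite{bb}, and Berger \cite{berger} showed that the constituents of its reduction are determined by a mod $p$ Galois representation. For any other field, Corollary \ref{B} says that $V$ imposes no condition on the socle of the reduction beyond the central character.

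For a prescribed $V$ and general $F$, admissible completions were constructed by global methods in \cite{ceggps} and \cite{pyv}. There $p>2$, and $V$ has to come from a Galois representation on an automorphic component of a deformation ring. The existence of an invariant norm, without admissibility, is the subject of the conjecture of Breuil--Schneider \cite{bs}; see \cite{vig}, \cite{dei}, \cite{aks}, \cite{assaf}, \cite{sor} for various cases. None of these works allows one to choose a representation inside the reduction. Ghate--Pandey \cite{gp} study the reduction of a finitely generated lattice in $V$ for small slopes, and leave open what its other Jordan--H\"older factors are, besides the irreducible quotients which they describe. By Corollary \ref{all} every irreducible representation with central character $\bar\zeta$ occurs.

The source of this freedom is a statement in characteristic $p$. Let $Z$ be the centre of $G$.

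\begin{thm}\label{C}
Assume $F\neq\Qp$. Let $\sigma$ be an irreducible smooth $k$-representation of $KZ$ with a central character and $\dim\sigma>1$. Let $\rho$ be a finite dimensional semisimple smooth $k$-representation of $KZ$ with the same central character. Then $\cInd_{KZ}^G\rho$ is a subquotient of $\cInd_{KZ}^G\sigma$.
\end{thm}

It is known in many cases that the universal supersingular quotient of $\cInd_{KZ}^G\sigma$ is large when $F\neq\Qp$. Non-supersingular constituents were found by Breuil \cite{icm} and Morra \cite{morra}, see also \cite{fllmr}, and the pro-$p$ Iwahori invariants were computed by Schein \cite{schein} and Hendel \cite{hendel}, see also \cite{cjs}. The vectors used in \S\ref{subquotients} are variants of theirs.

We now outline the proof of Theorem \ref{A}. We first need one invariant norm on $V$. The references above do not cover every $V$, so \S\ref{norms} gives a proof, which uses the self-duality of the Schneider--Stuhler resolution. Let $X$ be the reduction of a suitable finitely generated lattice. In \S\ref{lattices} we show that $X$ contains some $\cInd_{KZ}^G\sigma$. If it did not, the part of the lattice carried by half of the Bruhat--Tits tree would be dual to a finitely generated $A[[N_0]]$-module, which agrees with its own Frobenius pull-back outside codimension $[F:\Qp]\geq2$. This produces a vector of slope zero. Such modules were introduced by Colmez \cite{colmez}, and our use of them is inspired by the work of Schraen \cite{schraen} and Wu \cite{wu} on presentations of supersingular representations.

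By Theorem \ref{C}, $\kappa$ is then a quotient of a finitely generated lattice $\Theta$ in $V$. In \S\ref{lifting} we adapt the amalgamation argument of \cite[\S6]{pas} and \cite{bp} to embed $V$ in an admissible Banach space representation, in such a way that $\Theta\to\kappa$ factors through the image of $\Theta$ in its reduction. To include $p=2$ we glue along two maximal compact subgroups, as in \cite{ep}. Finally, in \S\ref{completions} a change of lattice in the manner of Ribet's lemma moves $\kappa$ to the bottom of the reduction.

One would like $E$ to be topologically irreducible as well. We do not prove this, and the question in \cite{pas} whether such completions have finite length remains open. By Ding \cite{ding} the answer is positive for $p>2$ when the locally analytic vectors have an infinitesimal character, but our construction does not supply one.

\section{Notation}\label{notation}
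Let $\pF:=\varpi\oF$, let $q=p^f$, let $e$ be the ramification index of $F$ and $d:=ef$. We fix an embedding $\Fq\subseteq k$ and a uniformizer $\varpi_L$ of $L$. Teichm\"uller lifts are written $[\lambda]$. Put
$$s:=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad \Pi:=\begin{pmatrix}0&1\\ \varpi&0\end{pmatrix},\quad t:=\begin{pmatrix}\varpi&0\\0&1\end{pmatrix},\quad n(z):=\begin{pmatrix}1&z\\0&1\end{pmatrix},$$
so that $t=s\Pi$ and $t\Pi=\varpi s$. Let $I\subset K$ be the Iwahori subgroup of matrices which are upper triangular modulo $\pF$, and $I_1$ its pro-$p$ Sylow subgroup. Put $\KK_0:=KZ$, $\KK_1:=\langle I,\Pi\rangle$, $K_m:=1+\varpi^mM_2(\oF)$ and $N_j:=n(\pF^j)$. The diagonal subgroup of $K$ is $T_0=H\times T_1$, where $T_1$ is pro-$p$ and $H$ consists of the matrices $\diag([a],[b])$. Let $\alpha:H\to k^\times$ send such a matrix to $a/b$.

For an $A$-module $Y$ we put $\ov Y:=Y\otimes_Ak$ and $Y^*:=\Hom_A(Y,A)$. The dual of a vector space $Y$ is $Y^\vee$; for $\pi$ this means the smooth dual. A \textit{lattice} in an $L$-vector space is an $A$-submodule which spans it and contains no line. We use the duality of \cite{st}. In particular, a unitary Banach space representation $E$ is admissible if and only if $(E^0)^*$ is finitely generated over the noetherian ring $A[[K]]$, or equivalently $\ov E$ is admissible.

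The tree $\TT$ has vertex set $G/\KK_0$ and edge set $G/\KK_1$. Let $x_0$ be the vertex fixed by $\KK_0$. Deleting the edge $\{x_0,\Pi x_0\}$ leaves two half-trees $\TT^+\ni x_0$ and $\Pi\TT^+$. The vertices of $\TT^+$ at distance $j$ from $x_0$ are the $n(z)t^jx_0$ with $z\in\oF/\pF^j$. Deleting $x_0$ from $\TT^+$ leaves the $q$ half-trees $n(z)t\TT^+$, $z\in\oF/\pF$.

The operator $U=\sum_{z\in\oF/\pF}n(z)t$ acts on the $N_0$-invariants of any representation of $G$, and commutes with $T_0$. We have
\begin{equation}\label{commute}
\begin{pmatrix}1&0\\c&1\end{pmatrix}n(z)t=n(z)t\begin{pmatrix}1-cz&-cz^2/\varpi\\ c\varpi&1+cz\end{pmatrix}.
\end{equation}
Hence $U$ preserves the invariants of $\bigl(\begin{smallmatrix}1+\pF^m&\oF\\ \pF^m&1+\pF^m\end{smallmatrix}\bigr)$ for every $m\geq1$.

From now on $V$ is as in \eqref{V}. It is absolutely irreducible as an $L[G]$-module, see \cite[\S7]{pas}. We have $V^{N_0}=\pi^{N_0}\otimes W^{N_0}$, where $W^{N_0}$ is a line. As $\pi$ is admissible, $U$ is locally finite on $V^{N_0}$. The non-zero eigenvalues of $U$ on $\pi^{N_0}$ are those of $qt$ on the Jacquet module. So on $V^{N_0}$ there is none if $\pi$ is supercuspidal; there is one, with square $\zeta(\varpi)\prod_\epsilon\epsilon(\varpi)^{m_\epsilon}$, if $\pi$ is special; and they are $\zeta(\varpi)/\chi_i\eta(\varpi)$, $i=1,2$, if $\pi=\Ind_B^G\chi_1\otimes\chi_2|\cdot|^{-1}$. This gives the description which follows Theorem \ref{A}.

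\section{Diagrams}
The facts in this section are standard, see \cite{vig}, \cite{colmez}, \cite{hu}. Let $R$ be $L$, $A$ or $k$. A \textit{diagram} $D$ over $R$ consists of a continuous representation $D_0$ of $\KK_0$ on a finite free $R$-module, with a central character, and an $IZ$-stable submodule $D_1$ with $D_0/D_1$ free, together with an extension of the action of $IZ$ on $D_1$ to $\KK_1$. It defines a coefficient system on $\TT$, with chain complex
$$\partial:C_1:=\cInd_{\KK_1}^G(D_1\otimes\delta)\longrightarrow C_0:=\cInd_{\KK_0}^GD_0,\quad [g,y]\mapsto[g,y]-[g\Pi,\Pi^{-1}y].$$
Here $\delta$ is trivial on $IZ$ and $\delta(\Pi)=-1$. Let $H_0(D)$ be the cokernel of $\partial$. For $j\geq0$ let $M_j\subseteq H_0(D)$ be the sum of the images of the $n(z)t^iD_0$ with $z\in\oF$ and $0\leq i\leq j$. Let $M:=\bigcup_jM_j$, and let $M_{-1}$ be the image of $D_1$.

If $Y$ is a representation of $N_0$, let
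$$\Phi Y:=R[N_0t]\otimes_{R[N_0]}Y=\bigoplus_{z\in\oF/\pF}n(z)t\otimes Y.$$
This is the representation of $N_0$ induced from the representation $t\otimes Y$ of $N_1$. The action of $G$ gives an $N_0$-equivariant map $\mu:\Phi M\to M$.

\begin{lem}\label{tree}
The map $D_0\to H_0(D)$ is injective, and $H_0(D)$, $H_0(D)/M$, $M$ and the $M/M_j$ are free $R$-modules. There is an exact sequence
\begin{equation}\label{selfsimilar}
0\to\Phi D_1\to D_0\oplus\Phi M\to M\to0,
\end{equation}
in which the last map is the sum of the inclusion and $\mu$. For $j\geq-1$, $\mu$ induces isomorphisms
\begin{equation}\label{shift}
\Phi(M/M_j)\cong M/M_{j+1},\qquad \Phi(M_{j+1}/M_j)\cong M_{j+2}/M_{j+1}.
\end{equation}
\end{lem}
\begin{proof}
For a subtree $\mathcal S$ let $H_0(\mathcal S)$ be the cokernel of $\partial$ on the chains supported on $\mathcal S$. Attaching one edge and its new endpoint to $\mathcal S$ replaces $H_0(\mathcal S)$ by its push-out along a translate of $D_1\hookrightarrow D_0$. So $H_0(\mathcal S)$ injects into the new module, with free quotient isomorphic to $D_0/D_1$. This proves the first sentence and shows that $M=H_0(\TT^+)$. The tree $\TT^+$ is obtained by joining $x_0$ to each $n(z)t\TT^+$ by one edge, which gives \eqref{selfsimilar}. Since $M_{j+1}=D_0+\mu(\Phi M_j)$, we get \eqref{shift}.
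\end{proof}

\begin{lem}\label{degree}
Let $R=k$ and $j\geq0$. Elements of $M_j^{N_0}$ which are linearly independent modulo $M_{j-1}$ are linearly independent over $k[U]$.
\end{lem}
\begin{proof}
By \eqref{shift}, their images under $U^i$ lie in $M_{j+i}$ and are linearly independent modulo $M_{j+i-1}$, for every $i\geq0$.
\end{proof}

Choose $m\geq1$ with $\pi^{K_m}\neq0$ and put
\begin{equation}\label{SS}
D_0:=\pi^{K_m}\otimes W,\qquad D_1:=D_0\cap\Pi D_0.
\end{equation}
The resolution of Schneider--Stuhler \cite{ss1}, tensored with $W$, is an exact sequence
\begin{equation}\label{resolution}
0\to C_1\xrightarrow{\ \partial\ }C_0\to V\to0.
\end{equation}
We have $D_1\neq D_0$, since $D_0$ is not stable under $G$. If $\Theta$ is a $G$-stable lattice in $V$, then the $D_i^\Theta:=D_i\cap\Theta$ form a diagram over $A$. By Lemma \ref{tree}, $H_0(D^\Theta)$ is torsion-free, so it is the sublattice of $\Theta$ generated by $D_0^\Theta$. If $\Theta$ is finitely generated over $A[G]$, then $H_0(D^\Theta)=\Theta$ for large $m$.

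\section{Invariant norms}\label{norms}
In this section $F$ is arbitrary and $\zeta$ is unitary. Let $D$ be the diagram \eqref{SS}. Since $\KK_i/Z$ is compact, $D_i$ has a $\KK_i$-invariant norm. We give $C_i$ the supremum norm, and denote completions by a hat. Thus $\wh C_i$ is the space of chains which tend to zero at infinity. We do the same for
$$C_0':=\cInd_{\KK_0}^GD_0^\vee,\qquad C_1':=\cInd_{\KK_1}^G(D_1\otimes\delta)^\vee.$$
Summation over vertices or edges gives continuous non-degenerate pairings between $\wh C_i$ and $\wh C_i'$. Let $\partial':C_0'\to C_1'$ be the transpose of $\partial$. Both maps are bounded.

\begin{lem}\label{onto}
If the cokernel of $\partial$ has no non-zero $G$-invariant seminorm, then $\wh\partial:\wh C_1\to\wh C_0$ is surjective. The same holds for $\partial'$.
\end{lem}
\begin{proof}
The quotient seminorm on the cokernel vanishes, so $C_0=\varpi_LC_0^0+\partial C_1$. The unit ball $C_0^0$ is finitely generated over $A[G]$. Hence $C_0^0\subseteq\varpi_LC_0^0+\partial(\varpi_L^{-c}C_1^0)$ for some $c$, and the assertion follows by successive approximation. The proof for $\partial'$ is identical.
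\end{proof}

\begin{lem}\label{notbijective}
Suppose that $L$ contains the eigenvalues of $U$ on $V^{N_0}$, and that $V$ has no negative slope. Then $\wh\partial$ is not bijective.
\end{lem}
\begin{proof}
Suppose that it is. The snake lemma and \eqref{resolution} identify $V$ with the kernel of $\wh C_1/C_1\to\wh C_0/C_0$. Let $V^+\subseteq V$ consist of the classes represented by chains supported on $\TT^+$. Finitely many edges and vertices can be ignored in these quotients, so
$$V=V^+\oplus\Pi V^+,\qquad V^+=\bigoplus_{z\in\oF/\pF^j}n(z)t^jV^+\quad(j\geq0).$$
In particular $V^+\neq0$. Choose a non-zero finite dimensional $N_0$-stable subspace of $V^+$. For large $j$ the group $N_j$ acts on it only through the factor $W$, hence unipotently, and so fixes a non-zero vector. The summands $n(z)t^jV^+$ are stable under $N_j$. Therefore $(t^jV^+)^{N_j}\neq0$, that is, $(V^+)^{N_0}\neq0$.

This space is stable under $U$, so it contains $y\neq0$ with $Uy=\lambda y$ and $|\lambda|\leq1$. Represent $y$ by $c\in\wh C_1$ supported on $\TT^+$. Let $a_j$ be the largest norm of a value of $c$ on an edge at distance $j$ from $x_0$. The $q$ chains $n(z)tc$ have disjoint supports, and their sum differs from $\lambda c$ by an element of $C_1$. Hence $a_j=|\lambda|a_{j+1}\leq a_{j+1}$ for all large $j$. As $a_j\to0$, this forces $a_j=0$ for large $j$. So $y=0$, a contradiction.
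\end{proof}

\begin{prop}\label{norm}
If $\zeta$ is unitary and all slopes of $V$ are positive, then $V$ has a $G$-invariant norm.
\end{prop}
\begin{proof}
We may replace $L$ by a finite extension. Suppose that there is no invariant norm. As $V$ is irreducible, it has no non-zero invariant seminorm, and $\wh\partial$ is surjective by Lemma \ref{onto}.

The cokernel of $\partial'$ is $\pi'\otimes W^\vee$, where $\pi'$ is the cokernel of the corresponding map for $\pi$. For $\pi$, the sequence \eqref{resolution} is a projective resolution in the category of smooth representations with the central character of $\pi$. Its transpose is obtained by applying $\Hom_G(\,\cdot\,,\mathcal H)$, where $\mathcal H$ is the space of locally constant functions on $G$ with this central character and compact support modulo $Z$. Thus $\pi'=\Ext^1(\pi,\mathcal H)$. By \cite[Thm.~III.3.1, \S IV.5]{ss2} this is zero if $\pi$ is supercuspidal, and otherwise it is the image of $\pi^\vee$ under the Zelevinsky involution. So $\pi'$ is a character if $\pi$ is special, and $\pi'\cong\pi^\vee$ if $\pi$ is a principal series.

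In the special case $\dim W>1$. Then $\pi'\otimes W^\vee$ is irreducible and finite dimensional, and the $n(z)$, $z\in F$, act on it by an unbounded set of operators. In the principal series case $\pi'\otimes W^\vee\cong V\otimes\zeta^{-1}\circ\det$ is a unitary twist of $V$. So in every case the cokernel of $\partial'$ has no non-zero invariant seminorm. By Lemma \ref{onto} the completion of $\partial'$ is surjective, and hence $\wh\partial$ is injective. This contradicts Lemma \ref{notbijective}.
\end{proof}

\section{Compactly induced representations}\label{induced}
In \S\ref{induced} and \S\ref{subquotients} we fix a smooth character $\bar\zeta:Z\to k^\times$. Representations of $G$ and $KZ$ are smooth $k$-representations with central character $\bar\zeta$. Let $\XX$ be the set of characters of $H$ which agree with $\bar\zeta$ on $H\cap Z$. The cyclic group $\langle\alpha\rangle$ of order $q-1$ acts simply transitively on $\XX$.

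Write $\chi\in\XX$ as $\diag([a],[b])\mapsto a^r(ab)^l$ with $1\leq r\leq q-1$. Put $r(\chi):=r$, and let $r=\sum_{j=0}^{f-1}r_jp^j$ be its expansion in base $p$. Then
\begin{equation}\label{rchi}
r(\chi\alpha^{-a})\equiv r(\chi)-2a\pmod{q-1}.
\end{equation}
Write $a\preceq r$ if each digit of $a$ is at most the corresponding digit of $r$. The monomials $\mathsf X^{r-a}\mathsf Y^a$ with $a\preceq r$ span an irreducible subrepresentation $\sigma_\chi$ of $\Sym^rk^2\otimes\det^l$, of dimension $\prod_j(r_j+1)>1$. Here $n(z)$ fixes $\mathsf X$ and sends $\mathsf Y$ to $\mathsf Y+z\mathsf X$. We have $\sigma_\chi^{N_0}=k\mathsf X^r$, and $H$ acts on this line by $\chi$. The irreducible representations of $KZ$ are the $\sigma_\chi$ and the characters, \cite{bl}. Put
$$P_\chi:=\cInd_{KZ}^G\sigma_\chi,\qquad v_\chi:=[1,\mathsf X^r].$$

The next lemma is well known, see \cite[\S2]{bp}.

\begin{lem}\label{weights}
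Let $X$ be a representation of $G$, and let $u\in X$ be fixed by $N_0T_1$, with $H$ acting on it by $\chi$.
\begin{itemize}
\item[(i)] If $I_1$ fixes $u$, then there is a $K$-equivariant map $\sigma_\chi\to X$ with
$$\mathsf X^{r-a}\mathsf Y^a\mapsto(-1)^{a+l}\sum_{\lambda\in\Fq}\lambda^an([\lambda])tu+\delta_{a,r}\Pi u,$$
where $0^0=1$. In particular $\mathsf X^r\mapsto\pm Uu$.
\item[(ii)] For all large $j$ there is a $G$-equivariant map $P_\chi\to X$ with $v_\chi\mapsto U^ju$.
\end{itemize}
\end{lem}
\begin{proof}
Let $\ell:\sigma_\chi\to k$ be the coefficient of $\mathsf Y^r$. The group $I$ acts by the same character on this quotient of $\sigma_\chi$ and on $\Pi u$. Hence $y\mapsto\sum_{g\in K/I}\ell(g^{-1}y)g\Pi u$ is well defined and $K$-equivariant. Evaluating it with the representatives $1$ and $n([\lambda])s$ gives (i).

If $u$ is fixed by $\bigl(\begin{smallmatrix}1&0\\ \pF^{m+1}&1\end{smallmatrix}\bigr)$ with $m\geq1$, then $Uu$ is fixed by $\bigl(\begin{smallmatrix}1&0\\ \pF^{m}&1\end{smallmatrix}\bigr)$, by \eqref{commute}. So $U^{j-1}u$ is fixed by $I_1$ for large $j$, and (ii) follows from (i) and Frobenius reciprocity.
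\end{proof}

Let $\sigma$ be an irreducible representation of $KZ$, and let $v\in\cInd_{KZ}^G\sigma$ span the $N_0$-invariants supported at $x_0$. An $N_0$-invariant function supported on $N_0t^jx_0$ is determined by an element of $\sigma^{N_0}$, and so is a multiple of $U^jv$. The $I_1$-orbits of vertices are the sets $N_0t^jx_0$ and their translates by $\Pi$. Therefore, as in \cite{bl},
\begin{equation}\label{basis}
\{U^jv,\ \Pi U^jv: j\geq0\}\ \text{ is a basis of }\ (\cInd_{KZ}^G\sigma)^{I_1}.
\end{equation}
By Lemma \ref{weights}, each $U^jv_\chi$ spans the $N_0$-invariants of a copy of $\sigma_\chi$ in $P_\chi$. On $I_1$-invariants we have $U\Pi=\bar\zeta(\varpi)\sum_\lambda n([\lambda])s$, which lies in $k[K]$. Hence there is $c_\chi\in k$ such that
\begin{equation}\label{UPi}
U\Pi U^jv_\chi=c_\chi U^jv_\chi\qquad(j\geq0).
\end{equation}

For a representation $X$ of $G$ put
$$\JJ(X):=X^{N_0}\otimes_{k[U]}k(U).$$
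This is a smooth representation of $T_0$ over the field $k(U)$, and $\JJ$ is left exact. A high power of $U$ moves the support of any element of $P_\chi^{N_0}$ into $\TT^+$. So $\JJ(P_\chi)$ is the line spanned by $v_\chi$.

\begin{prop}\label{free}
Suppose that $\JJ(X)^{T_1}$ contains linearly independent eigenvectors of $H$ with characters $\chi_1,\dots,\chi_h$. Then $X$ contains $P_{\chi_1}\oplus\dots\oplus P_{\chi_h}$. In particular $X$ contains $P_\chi$ whenever $\chi$ occurs in $\JJ(X)$.
\end{prop}
\begin{proof}
After scaling, represent the eigenvectors by $y_i\in X^{N_0}$. The orbit $T_0y_i$ is finite. So after multiplying $y_i$ by a non-zero polynomial in $U$ we may assume that $T_1$ fixes it and $H$ acts on it by $\chi_i$. Lemma \ref{weights} (ii) gives a map $\bigoplus_iP_{\chi_i}\to X$ under which the $v_i:=v_{\chi_i}$ stay linearly independent over $k[U]$.

If the kernel is non-zero, it contains a non-zero $I_1$-invariant vector $y$. By \eqref{basis}, $y=\sum_i(a_iv_i+\Pi b_iv_i)$ with $a_i,b_i\in k[U]$. By \eqref{UPi},
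$$Uy=\sum_i(Ua_i+c_{\chi_i}b_i)v_i,\qquad U\Pi y=\sum_i(c_{\chi_i}a_i+\bar\zeta(\varpi)Ub_i)v_i.$$
Both vectors lie in the kernel, so all these coefficients vanish. Since $\bar\zeta(\varpi)U^2-c_{\chi_i}^2\neq0$, we get $a_i=b_i=0$, a contradiction.

The last assertion holds because a non-zero smooth representation of the pro-$p$ group $T_1$ in characteristic $p$ has non-zero invariants.
\end{proof}

\begin{lem}\label{characters}
Let $\sigma$ be a character of $KZ$ and $\chi:=\sigma|_H$. Then $\cInd_{KZ}^G\sigma$ embeds in $P_\chi$.
\end{lem}
\begin{proof}
The group $KZ$ acts by $\sigma$ on $y:=\sum_{g\in K/I}\sigma(g)^{-1}g\Pi v_\chi=\Pi v_\chi\pm Uv_\chi$. For $j\geq1$, \eqref{UPi} gives $U^jy=c_\chi U^{j-1}v_\chi\pm U^{j+1}v_\chi$. So the vectors $U^jy$ and $\Pi U^jy$, $j\geq0$, are linearly independent. By \eqref{basis} the map $\cInd_{KZ}^G\sigma\to P_\chi$ defined by $y$ is injective on $I_1$-invariants, and hence injective.
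\end{proof}

\section{Subquotients of compact inductions}\label{subquotients}
In this section $F\neq\Qp$. We attach to each $\chi\in\XX$ a quotient $X_\chi$ of $P_\chi$, and find new characters in $\JJ(X_\chi)$. Put $r:=r(\chi)$, $P:=P_\chi$ and $v:=v_\chi$.

Let $\CC$ be the space of locally constant functions $\oF\to k$, with the actions
$$(n(b)\varphi)(z):=\varphi(z-b),\qquad(\diag([a],[b])\varphi)(z):=\varphi([b/a]z).$$
Let $\xi\in\CC$ be reduction modulo $\pF$. Let $\CC_r$ be spanned by the linearly independent functions $\xi^a$ with $a\preceq r$, and let $\CC_r'$ be spanned by those with $a\neq r$. Both spaces are stable under $N_0$. As $r\geq1$, $\CC_r'$ contains the constants. Put
$$\EE_r:=\{\varphi\in\CC:(n(b)-1)\varphi\in\CC_r\text{ for all }b\in\oF\}.$$
The dual of $\CC$ is the regular local ring $k[[N_0]]$ of dimension $d$. Let $\mm$ be its maximal ideal. The orthogonal of $\CC_r$ is an $\mm$-primary ideal $\mathfrak a$, and $\EE_r/\CC_r$ is dual to $\mathfrak a/\mm\mathfrak a$. By Krull's height theorem
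\begin{equation}\label{krull}
d\leq\dim\EE_r/\CC_r<\infty.
\end{equation}

Choose $m\geq3$ such that all functions in $\EE_r$ factor through $\oF/\pF^m$. Put $u:=U^{m-1}v$, and define an injection
$$\iota:\EE_r\to P,\qquad\iota(\varphi):=\sum_{z\in\oF/\pF^m}\varphi(z)n(z)t^mv.$$
It is $N_0$-equivariant, $h\iota(\varphi)=\chi(h)\iota(h\varphi)$ for $h\in H$, and $\iota(\xi^a)=\sum_\lambda\lambda^an([\lambda])tu$. Let $\Sigma$ be the $K$-span of $U^mv=Uu$. By Lemma \ref{weights} (i), for a suitable sign,
\begin{equation}\label{Sigma}
\Sigma=\iota(\CC_r')\oplus k(\iota(\xi^r)-w),\qquad w:=\pm\Pi u.
\end{equation}

Let $P_{\leq j}$ be the space of functions in $P$ supported within distance $j$ of $x_0$, and put $D_1:=P_{\leq m-1}+\Pi P_{\leq m-1}$. This is the space of functions in $P_{\leq m}$ which vanish on $N_0t^mx_0$. It contains $w$ and meets $\iota(\EE_r)$ trivially, so $D_1\cap\Sigma=0$ by \eqref{Sigma}. Hence $D_1$ and $D_0:=P_{\leq m}/\Sigma$ form a diagram, and $\iota$ induces an injection
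\begin{equation}\label{inject}
\EE_r/\CC_r\hookrightarrow D_0/D_1.
\end{equation}

Put $X_\chi:=H_0(D)$. The inclusion $\sigma_\chi\subseteq D_0$ gives a map $P\to X_\chi$, which restricts on $P_{\leq m}$ to the projection onto $D_0$. Indeed, if the two maps agree on $P_{\leq j}$ with $j<m$, then they agree on $\Pi P_{\leq j}\subseteq D_1$, and so on $P_{\leq j+1}$ by $K$-equivariance. Thus $X_\chi$ is a quotient of $P_\chi$ in which $U^mv_\chi$ is zero. From here on we compute in $X_\chi$, and $M$, $M_j$, $\mu$ refer to this diagram.

For $\varphi\in\EE_r$ put $y_\varphi:=\sum_{\lambda\in\Fq}n([\lambda])t\,\iota(\varphi)\in M_1$. We call $\varphi$ \textit{good} if $y_\varphi+D_0$ contains an $N_0$-invariant vector.

\begin{lem}\label{good}
A function $\varphi\in\EE_r$ is good in each of the following cases:
\begin{itemize}
\item[(i)] $(n(b)-1)\varphi\in\CC_r'$ for all $b\in\oF$;
\item[(ii)] $e\geq2$;
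\item[(iii)] $e=1$ and $\dim\sigma_\chi\leq p-1$.
\end{itemize}
\end{lem}
\begin{proof}
Let $c(b)$ be the coefficient of $\xi^r$ in $(n(b)-1)\varphi$. The map $c:\oF\to k$ is additive, and \eqref{Sigma} gives
$$(n(b)-1)\iota(\varphi)=c(b)w\quad\text{in }X_\chi.$$
Since $N_1$ acts trivially on $\CC_r$, the function $(n(b)-1)\varphi$ is $N_0$-invariant for $b\in\pF$, hence constant. So $c$ vanishes on $\pF$.

Write $b+[\lambda]=[\lambda+\bar b]+\varpi\beta(b,\lambda)$. In $\Phi M$ we have
$$\gamma(b):=(n(b)-1)\sum_\lambda n([\lambda])t\otimes\iota(\varphi)=\sum_\lambda c(\beta(b,\lambda))\,n([\lambda+\bar b])t\otimes w.$$
Thus $\gamma$ is a continuous $1$-cocycle of $N_0$ with values in $\Phi(kw)\cong k[N_0/N_1]$, and $\mu\gamma(b)=(n(b)-1)y_\varphi$. Let $\sigma_u\subseteq D_0$ be the $K$-span of $u$, which is isomorphic to $\sigma_\chi$. As $tw=\pm\bar\zeta(\varpi)su$, the map $\mu$ sends $\Phi(kw)$ into $\sigma_u$. We must show that the class of $\mu\gamma$ in $H^1(N_0,D_0)$ is zero.

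In case (i), $c=0$ and so $\gamma=0$.

In case (ii), $\oF/\pF^2$ is killed by $p$. So there is an additive map $\tilde c:\oF/\pF^2\to k$ with $\tilde c(\varpi b)=c(b)$. The cocycles $\gamma$ and $b\mapsto\tilde c(b)\sum_\lambda n([\lambda])t\otimes w$ agree on $N_1$. By Shapiro's lemma they are cohomologous. Hence $\mu\gamma$ is cohomologous to $b\mapsto\tilde c(b)Uw$, and $Uw\in\sigma_u^{N_0}=ku$. Finally $b\mapsto\tilde c(b)u$ is the coboundary of
$$-\sum_{z\in\oF/\pF^2}\tilde c(z)n(z)t^2U^{m-3}v\in D_0.$$

In case (iii), $N_0\cong\Zp^f$ with $f\geq2$, and $k[N_0/N_1]$ is the tensor product of $f$ copies of $k[\ZZ/p]$. By the K\"unneth formula, $H^1(N_0,k[N_0/N_1])$ is spanned by products of a class in $H^1(\Zp,k[\ZZ/p])$ for one factor with invariant vectors in the $f-1\geq1$ other factors. The invariants of $k[\ZZ/p]$ form the $(p-1)$-st power of its augmentation ideal. So $\gamma$ is cohomologous to a cocycle with values in $\mm^{p-1}\Phi(kw)$. The image of this space under $\mu$ lies in $\mm^{p-1}\sigma_u$, which is zero because $\dim\sigma_u\leq p-1$.
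\end{proof}

\begin{lem}\label{newvectors}
Let $\varphi_1,\dots,\varphi_h\in\EE_r$ be good and linearly independent modulo $\CC_r$, with $H$ acting on $\varphi_i$ by $\alpha^{-a_i}$. Then $\JJ(X_\chi)$ contains linearly independent eigenvectors of $H$ with characters $\chi\alpha^{-a_1},\dots,\chi\alpha^{-a_h}$.
\end{lem}
\begin{proof}
The group $H$ acts on $y_{\varphi_i}$ by $\chi\alpha^{-a_i}$. Its order is prime to $p$, so $y_{\varphi_i}+D_0$ contains an $N_0$-invariant vector with the same character. These vectors lie in $M_1$ and are linearly independent modulo $M_0$, by \eqref{inject} and \eqref{shift}. Now apply Lemma \ref{degree}.
\end{proof}

Write $\chi\rightsquigarrow\chi'$ if $P_{\chi'}$ is a subquotient of $P_\chi$. This relation is transitive.

\begin{lem}\label{moves}
The following hold.
\begin{itemize}
\item[(i)] If $e\geq2$, then $\chi\rightsquigarrow\chi\alpha^{-1}$ and $\dim\JJ(X_\chi)\geq2$.
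\item[(ii)] If $e=1$, $0\leq j<f$ and $r\neq(p-1)p^j$, then $\chi\rightsquigarrow\chi\alpha^{-(r_j+1)p^j}$. Moreover $\dim\JJ(X_\chi)$ is at least the number of such $j$.
\end{itemize}
In particular $\JJ(X_\chi)\neq0$ for every $\chi\in\XX$, and $\dim\JJ(X_\chi)\geq2$ for some $\chi\in\XX$.
\end{lem}
\begin{proof}
We apply Lemma \ref{newvectors} and Proposition \ref{free} to suitable functions.

Let $e\geq2$. All of $\EE_r$ is good, so \eqref{krull} gives the bound on the dimension. The function $[z_0]+\varpi[z_1]+\cdots\mapsto z_1$ is additive, as $\oF/\pF^2$ has characteristic $p$. So it lies in $\EE_r$. It does not lie in $\CC_r$, and $H$ acts on it by $\alpha^{-1}$. This proves (i).

Let $e=1$. For $z=[z_0]+p[z_1]+\cdots$ put
$$\varphi_j(z):=\begin{cases}z_0^{(r_j+1)p^j}&\text{if }r_j\leq p-2,\\ z_1^{p^{j+1}}&\text{if }r_j=p-1.\end{cases}$$
These $f$ functions are linearly independent modulo $\CC_r$, and $H$ acts on $\varphi_j$ by $\alpha^{-(r_j+1)p^j}$. Each $(n(b)-1)\varphi_j$ lies in the span of the $\xi^{ip^j}$ with $0\leq i\leq r_j$. In the first case this is the binomial formula. In the second it follows from the addition law for Witt vectors,
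$$(z+b)_1^p=z_1^p+b_1^p-\sum_{i=1}^{p-1}\frac1p\binom piz_0^ib_0^{p-i}.$$
So $\varphi_j\in\EE_r$. If $r\neq r_jp^j$, then $\varphi_j$ is good by Lemma \ref{good} (i). If $r=r_jp^j$ with $r_j\leq p-2$, it is good by Lemma \ref{good} (iii). This proves (ii).

When $e=1$, at most one of the $f\geq2$ indices $j$ is excluded in (ii). None is excluded if $r=q-1$, or if $r=1$ and $p$ is odd. By \eqref{rchi} one of these two cases occurs for some $\chi\in\XX$.
\end{proof}

\begin{prop}\label{connected}
We have $\chi\rightsquigarrow\chi'$ for all $\chi,\chi'\in\XX$.
\end{prop}
\begin{proof}
For $e\geq2$ this follows from Lemma \ref{moves} (i). Let $e=1$. Since $\alpha^{-p}$ generates $\langle\alpha\rangle$, it suffices to prove $\chi\rightsquigarrow\chi\alpha^{-p}$ for every $\chi$. We use Lemma \ref{moves} (ii).

If $r_1=0$, take $j=1$. If $r_1>0$ and $r_0=p-1$, take $j=0$. In the remaining case $r_1>0$ and $r_0\leq p-2$, and $j=0$ gives $\chi\rightsquigarrow\chi_1:=\chi\alpha^{-(r_0+1)}$. By \eqref{rchi}, $r(\chi_1)$ is congruent modulo $q-1$ to
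$$r':=(p-2-r_0)+(r_1-1)p+\sum_{j\geq2}r_jp^j.$$
If $r'\neq0$, then $r(\chi_1)=r'\neq p-1$, and $j=0$ gives $\chi_1\rightsquigarrow\chi_1\alpha^{-(p-1-r_0)}=\chi\alpha^{-p}$. If $r'=0$, then $r_0=p-2$ and $r(\chi_1)=q-1$, and $j=f-1$ gives $\chi_1\rightsquigarrow\chi_1\alpha^{-q}=\chi\alpha^{-p}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Choose $\chi\in\XX$ with $\dim\JJ(X_\chi)\geq2$. By Proposition \ref{free}, $X_\chi$ contains some $P_{\chi'}$. Let $Y$ be the quotient of $X_\chi$ by the kernel of $P_{\chi'}\to X_{\chi'}$. There is an exact sequence
$$0\to X_{\chi'}\to Y\to X_\chi/P_{\chi'}\to0.$$
The kernel of $\JJ(X_\chi)\to\JJ(X_\chi/P_{\chi'})$ is the line $\JJ(P_{\chi'})$. This line maps to zero in $\JJ(Y)$, because a power of $U$ kills $v_{\chi'}$ in $X_{\chi'}$. Hence the image of $\JJ(X_\chi)$ in $\JJ(Y)$ is non-zero and meets $\JJ(X_{\chi'})$ trivially. The latter space is non-zero as well, and each of the two contains an eigenvector of $H$ fixed by $T_1$. By Proposition \ref{free}, $Y$ contains some $P_{\chi_1}\oplus P_{\chi_2}$.

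Together with Proposition \ref{connected} this shows that $P_\chi\oplus P_\chi$ is a subquotient of $P_\chi$. Iterating, and using Proposition \ref{connected} again, we find that every finite direct sum $\bigoplus_iP_{\chi_i}$ is a subquotient of $\cInd_{KZ}^G\sigma$. By Lemma \ref{characters}, $\cInd_{KZ}^G\rho$ embeds in such a sum.
\end{proof}

\section{Finitely generated lattices}\label{lattices}

\begin{prop}\label{large}
Assume that $F\neq\Qp$ and that $0$ is not a slope of $V$. Let $\Theta$ be a $G$-stable lattice in $V$, finitely generated over $A[G]$. Then $\JJ(\ov\Theta)\neq0$.
\end{prop}
\begin{proof}
Write $\Theta=H_0(D)$, where $D:=D^\Theta$ is formed with a large $m$ in \eqref{SS}, and let $M\subseteq\Theta$ be as in Lemma \ref{tree}. By that lemma $\ov M$ is the corresponding subspace of $\ov\Theta=H_0(\ov D)$. Suppose that $\JJ(\ov\Theta)=0$. Then $\ov M{}^{N_0}\subseteq\ov D_0$ by Lemma \ref{degree}, so this space is finite dimensional. By Nakayama's lemma the compact module $M^*$ is finitely generated over
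$$S:=A[[N_0]]\cong A[[Y_1,\dots,Y_d]].$$

We first show that $M^*$ has positive rank. Choose $c$ such that $N_c$ acts trivially on $\ov D_0$. Then $N_{c+j}$ acts trivially on $\ov M_j$. By \eqref{shift} this space has dimension at least $q^j$, since $D_0\neq D_1$. Taking $c+j=ei$ and dualizing, we get
$$\dim_kM^*/(\varpi_L,Y_1^{p^i},\dots,Y_d^{p^i})M^*\geq q^{-c}p^{di}$$
for large $i$. So the Hilbert--Samuel polynomial of $M^*/\varpi_LM^*$ has degree $d$. As $\varpi_L$ is not a zero divisor on $M^*$, this module has dimension $d+1$, and hence positive rank.

Let $\wh M$ be the $\varpi_L$-adic completion of $M$, and let $\CC_A$ be the module of continuous functions $\oF\to A$, so that $\CC_A^*\cong S$. By duality
$$Q:=\Hom_{A[N_0]}(\CC_A,\wh M)\cong\Hom_S(M^*,S)$$
is a non-zero finitely generated $S$-module. We identify $\Phi\CC_A$ with $\CC_A$, by sending $n(z)t\otimes\varphi$ to the function which is supported on $z+\pF$ and equals $\varphi(z')$ at $z+\varpi z'$. For $\theta\in Q$ put
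$$\theta^\Phi:=\mu\circ\Phi\theta:\ \CC_A=\Phi\CC_A\to\Phi\wh M\to\wh M.$$

We claim that the $\theta^\Phi$ generate $Q$ over $A[N_0]$. The dual of \eqref{selfsimilar} is an exact sequence of $S$-modules
$$0\to M^*\to D_0^*\oplus(\Phi M)^*\to(\Phi D_1)^*\to0.$$
The modules $D_0^*$ and $(\Phi D_1)^*$ are finite over $A$, so their supports have codimension at least $d\geq2$ in the regular ring $S$. Therefore $\Hom_S(\,\cdot\,,S)$ and $\Ext^1_S(\,\cdot\,,S)$ vanish on them. This is where $F\neq\Qp$ is used. It follows that composition with $\mu$ is an isomorphism $\Hom_{A[N_0]}(\CC_A,\Phi\wh M)\to Q$. By Frobenius reciprocity
$$\Hom_{A[N_0]}(\Phi\CC_A,\Phi\wh M)=\bigoplus_{z\in\oF/\pF}\Hom_{A[N_1]}(n(z)t\otimes\CC_A,\,t\otimes\wh M),$$
so every element of this module has the form $\sum_zn(-z)\circ\Phi\theta_z$ with $\theta_z\in Q$. This proves the claim.

Let $\mathbf 1\in\CC_A$ be the constant function and put $Y:=\{\theta(\mathbf 1):\theta\in Q\}\subseteq\wh M^{N_0}$. This is a quotient of the $N_0$-coinvariants of $Q$, so it is finitely generated over $A$. Since $\theta^\Phi(\mathbf 1)=U\theta(\mathbf 1)$, the claim gives $UY=Y$.

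Moreover $Y\neq0$. Indeed, if every $\theta\in Q$ kills the functions on $\oF/\pF^j$, then every $\theta^\Phi$ kills the functions on $\oF/\pF^{j+1}$, and by the claim so does every $\theta\in Q$. Locally constant functions are dense in $\CC_A$, so $Y=0$ would imply $Q=0$.

For $y\in\wh M$ let $\nu_j(y)$ be the $\varpi_L$-adic norm of the image of $y$ in $\wh M/M_j$. By \eqref{shift} we have $\nu_{j+1}(Uy)=\nu_j(y)$ for $y\in Y$. As $UY=Y$, the number $\max_{y\in Y}\nu_j(y)$ is independent of $j\geq0$. It tends to zero with $j$, because $Y$ is finitely generated. So it is zero, and $Y\subseteq M_0\subseteq V$. Thus $U$ is an automorphism of a non-zero finite free $A$-submodule of $V^{N_0}$. Then $0$ is a slope of $V$, contrary to the assumption.
\end{proof}

\begin{cor}\label{all}
Assume that $F\neq\Qp$, that $\zeta$ is unitary and that all slopes of $V$ are positive. Then $V$ contains a $G$-stable lattice $\Theta$ which is finitely generated over $A[G]$. For any such $\Theta$, and any finite dimensional semisimple smooth $k$-representation $\rho$ of $KZ$ with central character $\bar\zeta$, the representation $\cInd_{KZ}^G\rho$ is a subquotient of $\ov\Theta$. In particular so is every irreducible smooth $k$-representation of $G$ with central character $\bar\zeta$.
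\end{cor}
\begin{proof}
By Proposition \ref{norm} and irreducibility, any non-zero vector of $V$ generates a lattice. By Propositions \ref{large} and \ref{free}, $\ov\Theta$ contains some $P_\chi$. Now apply Theorem \ref{C}.
\end{proof}

\section{Lifting}\label{lifting}
In this section $F$ is arbitrary. Put $K':=\Pi K\Pi^{-1}$. The group $G^0:=\{g\in G:\det g\in\oF^\times\}$ is the amalgam of $K$ and $K'$ along $I$, \cite[II.1.4]{serre}. The subgroup $G^+:=G^0\times\varpi^{\ZZ}$ has index $2$ in $G$. We need the following consequence of the uniqueness of projective envelopes.

\begin{lem}[{\cite[Prop.~4.5]{pas}}]\label{twosurj}
Let $Q$ and $Q'$ be isomorphic finitely generated projective $A[[I]]$-modules, with surjections onto the same module $Y$. Then there is an isomorphism $Q\to Q'$ which commutes with the two surjections.
\end{lem}

\begin{prop}\label{glue}
Let $\Theta$ be a $G$-stable lattice in $V$, finitely generated over $A[G]$. Let $\psi:\Theta\to\kappa$ be a $G$-equivariant surjection onto an admissible smooth $k$-representation. Then there is a $G$-stable lattice $\Theta_1\supseteq\Theta$ in $V$, whose completion is the unit ball of an admissible Banach space representation, and such that
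$$\Theta\cap\varpi_L\Theta_1\subseteq\Ker\psi.$$
\end{prop}
\begin{proof}
Write $\Theta=H_0(D)$ with $D:=D^\Theta$, and put $D_0':=\Pi D_0\subseteq\Theta$. The edge $\{x_0,\Pi x_0\}$ is a fundamental domain for $G^0$ on $\TT$. So a $G^0$-equivariant map out of $\Theta$ is the same as a $K$-equivariant map on $D_0$ and a $K'$-equivariant map on $D_0'$ which agree on $D_1$.

We first glue modulo $\varpi_L$. Let $\Omega:=C(K,k)^h$ and $\Omega':=C(K',k)^h$, where $C$ denotes continuous functions. By admissibility, for large $h$ there are embeddings
$$i_1:\kappa\hookrightarrow\Omega,\quad i_2:\ov D_0\hookrightarrow\Omega,\qquad i_1':\kappa\hookrightarrow\Omega',\quad i_2':\ov{D_0'}\hookrightarrow\Omega',$$
the first two $K$-equivariant and the last two $K'$-equivariant. The modules $A[[K]]^h$ and $A[[K']]^h$ are both free of rank $h(q+1)$ over $A[[I]]$. Through the duals of these embeddings both of them surject onto $\kappa^\vee$, and both surject onto $\ov D_1^\vee$. Apply Lemma \ref{twosurj} twice, reduce and dualize. We obtain $I$-equivariant isomorphisms $\phi_1,\phi_2:\Omega'\to\Omega$ with
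$$\phi_1i_1'=i_1\ \text{ on }\kappa,\qquad\phi_2i_2'=i_2\ \text{ on }\ov D_1.$$

Next we lift. Let $\BB:=C(K,A)^{2h}$ and $\BB':=C(K',A)^{2h}$, so that $\ov\BB=\Omega\oplus\Omega$ and $\ov{\BB'}=\Omega'\oplus\Omega'$. By Frobenius reciprocity $\Hom_K(D_0,\BB)=(D_0^*)^{2h}$ surjects onto $\Hom_K(\ov D_0,\ov\BB)$. Choose a $K$-equivariant $j:D_0\to\BB$ which lifts $(i_1\psi,i_2)$. In the same way choose a $K'$-equivariant $j':D_0'\to\BB'$ which lifts $(i_1'\psi,i_2')$. The reductions $\bar\jmath$ and $\bar\jmath'$ are injective, and $(\phi_1\oplus\phi_2)\bar\jmath'=\bar\jmath$ on $\ov D_1$. Consider the $A[[I]]$-module
$$Y:=\{(a,\beta)\in D_1^*\times\ov\BB{}^\vee:\ \bar a=\beta\circ\bar\jmath\ \text{ on }\ov D_1\}$$
and the maps
$$\BB^*\to Y,\quad b\mapsto(b\circ j,\ \bar b),\qquad\quad(\BB')^*\to Y,\quad b\mapsto(b\circ j',\ \bar b\circ(\phi_1\oplus\phi_2)^{-1}).$$
The first is surjective. Indeed, $\BB^*\to D_1^*$ is surjective by Nakayama's lemma. Given $(a,\beta)\in Y$, lift $\beta$ to $b\in\BB^*$. Then $a-b\circ j\in\varpi_LD_1^*$, and we may correct $b$ by an element of $\varpi_L\BB^*$. The second map is surjective for the same reason. By Lemma \ref{twosurj} and duality there is an $I$-equivariant isomorphism $\phi:\BB'\to\BB$ which lifts $\phi_1\oplus\phi_2$ and satisfies $\phi j'=j$ on $D_1$.

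Transport the action of $K'$ to $\BB$ by $\phi$. Together with the action of $K$ this defines an action of $G^0$, which we extend to $G^+$ by letting $\varpi$ act by the unit $\zeta(\varpi)$. The maps $j$ and $\phi j'$ define a $G^+$-equivariant map $J:\Theta\to\BB$. Both summands of $\ov\BB=\Omega\oplus\Omega$ are stable under $G^+$, and $i_1$ is a $G^+$-equivariant embedding of $\kappa$ into the first one. The first component of $J$ modulo $\varpi_L$ agrees with $i_1\psi$ on $D_0$ and on $D_0'$, hence on $\Theta$. Therefore
\begin{equation}\label{kernel}
y\in\Theta,\quad J(y)\in\varpi_L\BB\quad\Longrightarrow\quad\psi(y)=0.
\end{equation}

Let $E_1:=\Ind_{G^+}^G(\BB\otimes_AL)$, with the supremum norm. As a representation of $K$ it is isomorphic to $C(K,L)^{4h}$, so it is an admissible unitary Banach space representation of $G$. The map $y\mapsto(g\mapsto J(gy))$ extends to a non-zero $G$-equivariant map $V\to E_1$, which is injective because $V$ is irreducible. Put $\Theta_1:=V\cap E_1^0$. This lattice contains $\Theta$, and $\Theta\cap\varpi_L\Theta_1\subseteq\Ker\psi$ by \eqref{kernel}. Its completion is the unit ball of the closure of $V$ in $E_1$, and closed subrepresentations of $E_1$ are admissible.
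\end{proof}

\section{Admissible completions}\label{completions}

\begin{proof}[Proof of Theorem \ref{A}]
Since $\kappa$ is admissible, $\rho:=\soc_K\kappa$ is finite dimensional. By assumption $\kappa$ is a quotient of $\cInd_{KZ}^G\rho$. By Corollary \ref{all}, some $G$-stable submodule $\Theta$ of a lattice in $V$ admits a $G$-equivariant surjection $\psi:\Theta\to\kappa$. As $\kappa$ is finitely generated, we may take $\Theta$ finitely generated over $A[G]$. It is non-zero, so it spans $V$ and is a lattice.

Let $\Theta_1$ be given by Proposition \ref{glue}. Consider the $G$-stable $A$-submodules $\Lambda$ of $V$ such that
$$\Lambda\supseteq\varpi_L\Theta_1,\qquad\Lambda\cap\Theta=\Ker\psi.$$
The module $\varpi_L\Theta_1+\Ker\psi$ is one of them, and by Zorn's lemma we may choose a maximal one $\Lambda$. Then $\kappa\cong\Theta/\Ker\psi$ embeds in $V/\Lambda$. By maximality every non-zero $A[G]$-submodule of $V/\Lambda$ meets $\kappa$.

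Put $\Theta_2:=\varpi_L^{-1}\Lambda$. It contains $\Theta_1$, so it spans $V$. Since $\kappa\neq0$ we have $\Lambda\neq V$. Hence the $G$-stable subspace $\bigcap_i\varpi_L^i\Theta_2$ is proper, and so it is zero. Thus $\Theta_2$ is a lattice. Let $E$ be the completion of $V$ for the norm with unit ball $\Theta_2$. Then
$$\ov E=\Theta_2/\varpi_L\Theta_2=\varpi_L^{-1}\Lambda/\Lambda$$
is the submodule of $V/\Lambda$ killed by $\varpi_L$. It contains $\kappa$, and each of its non-zero $G$-stable subspaces meets $\kappa$.

Finally, restriction embeds $(E^0)^*=\Theta_2^*$ in $\Theta_1^*$, which is finitely generated over the noetherian ring $A[[K]]$. So $E$ is admissible.
\end{proof}

It remains to see that the hypotheses on $V$ are needed. The argument is close to that of \cite[Lem.~7.10]{pas}.

\begin{prop}\label{ordinary}
Suppose that $V$ has an admissible unitary completion $E$. Then $\zeta$ is unitary and $V$ has no negative slope. If $0$ is a slope, then $\ov E$ has length at most $2$.
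\end{prop}
\begin{proof}
The centre acts by isometries and $U$ has norm at most $1$, which gives the first assertion.

Suppose that $0$ is a slope. Extending $L$ does not decrease the length of $\ov E$. So we may assume that there is a common eigenvector $y\in V^{N_0}\cap E^0$ of $T_0$ and $U$, with $Uy=\lambda y$ and $\lambda\in A^\times$. Let $\Theta:=A[G]y$. The image $\bar y$ of $y$ generates $\ov\Theta$ and is fixed by the pro-$p$ group $N_0T_1$. Let $H$ act on it by $\chi$. Since $\bar y=\bar\lambda^{-j}U^j\bar y$ for all $j$, Lemma \ref{weights} (ii) shows that $\ov\Theta$ is a quotient of $P_\chi/(T-\bar\lambda)$. Here $T$ is the Hecke operator of \cite{bl}, which sends $v_\chi$ to $Uv_\chi$. As $\bar\lambda\neq0$, this quotient has the same constituents as a principal series representation, \cite[Thm.~30]{bl}. So it is admissible and has length at most $2$.

Hence the completion $E'$ of $V$ with respect to $\Theta$ is admissible. The map $E'\to E$ has dense image, and the image of a morphism of admissible representations is closed, \cite{st}. So the map is surjective. The image of the unit ball of $E'$ is then commensurable with $E^0$, and its reduction is a quotient of $\ov\Theta$. Reductions of commensurable $G$-stable lattices have the same length, and the assertion follows.
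\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
Assume (a). If $E$ is an admissible unitary completion of $V$, then $\ov E$ is non-zero and admissible with central character $\bar\zeta$. So is its socle, since $\ov E$ satisfies the descending chain condition. Conversely, a semisimple admissible representation is generated by its $K$-socle, and Theorem \ref{A} applies to it. So (a) implies (b).

Let $\kappa_0$ be an irreducible subrepresentation of $\Ind_B^G\bar\zeta\otimes1$. Applying (b) to $\kappa_0^{\oplus3}$ gives (c). Proposition \ref{ordinary} shows that (c) implies (a).
\end{proof}

\end{document}
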